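\documentclass{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{maintheorem}[equation]{Main Theorem}
\newtheorem{technical}[equation]{Main Technical Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\setlist[enumerate]{label=(\roman*)}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
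\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\op}{\mathrm{op}}

\title[Finite flat descent for telescopic K-theory]{Finite flat descent for telescopic K-theory\\ via the cyclotomic trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $n\ge1$, the $T(n+1)$-localized algebraic $K$-theory of $T(n)$-local commutative ring spectra satisfies descent along every finite flat extension, ramified or not. More generally, descent holds along every dualizable extension with nowhere vanishing Euler characteristic. At this height, the result replaces the hypothesis on $K_0$ in the descent theorem of Clausen, Mathew, Naumann, and Noel by a condition on geometric points. We also determine which classes in $K_0$ become invertible after localization, and for which finite group actions the assembly map becomes an equivalence. The proof combines the cyclotomic trace with a unipotence theorem for topological Hochschild homology.
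\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Algebraic $K$-theory fails to satisfy descent even for Galois extensions of fields. Thomason \cite{Tho} showed that the defect disappears after $K(1)$-localization, and this is what links $K$-groups to \'etale cohomology. The red-shift program of Ausoni and Rognes \cite{AR} predicts a similar picture at every chromatic height. A commutative ring spectrum of height $n$ should be studied through the $T(n+1)$-localization of its $K$-theory, and this localization should be computable by descent.

Fix a prime $p$ and an integer $n\ge1$, and write $LK$ for $L_{T(n+1)}K$. Given a map $A\to B$ of $T(n)$-local commutative ring spectra and an associative $A$-algebra $R$, there is a \emph{descent map}
\begin{equation}\label{eq:descent}
LK(R)\longrightarrow \Tot LK\bigl(B^{\otimes_A(\bullet+1)}\otimes_AR\bigr).
\end{equation}
We ask for which finite extensions $A\to B$ it is an equivalence.

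The appropriate meaning of finite is that $B$ belongs to the category $\cD(A)$ of dualizable $T(n)$-local $A$-modules. A \emph{geometric point} of $A$ is a map of commutative ring spectra $\xi\colon A\to E$ to the height $n$ Lubin--Tate theory of an algebraically closed field. The fiber of a module $M$ at $\xi$ is $M_\xi=E\otimes_AM$. We call $B$ \emph{finite flat} if it is dualizable and every $\pi_*B_\xi$ is a nonzero free $\pi_*E$-module on generators of even degree. Our main result has the following consequence.

\begin{theorem}[Finite flat descent]\label{flat}
If $A\to B$ is finite flat, then the descent map \eqref{eq:descent} is an equivalence for every $R$.
\end{theorem}

There are two lines of earlier work. The first concerns Galois extensions in the sense of Rognes \cite{Rog}, for which descent was conjectured in \cite[Conjecture~4.2]{AR}. Clausen, Mathew, Naumann, and Noel proved the conjecture for $p$-groups \cite[Corollary~4.16]{CMNN2}. Ben-Moshe, Carmeli, Schlank, and Yanovski treated $\pi$-finite $p$-groups \cite{BCSY}. According to \cite[Remark~3.30]{Jin}, Burklund and Clausen have announced a proof for all finite groups. We have not seen that work, and we claim no priority for the Galois case.

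The second line allows ramification, at the price of a hypothesis on $K$-theory itself.

\begin{theorem}[Clausen--Mathew--Naumann--Noel \cite{CMNN1}]\label{CMNN}
Let $A\to B$ be a map of commutative ring spectra such that $B$ is a perfect $A$-module. Suppose that the following holds.
\begin{itemize}
\item[{$[K]$}] The transfer $K_0(B)\otimes\Q\to K_0(A)\otimes\Q$ is surjective.
\end{itemize}
Then $K$-theory satisfies descent along $A\to B$ after every telescopic localization.
\end{theorem}

For discrete rings, $[K]$ holds for all finite locally free covers, because classes of rank zero in $K_0$ are nilpotent. For dualizable modules over $T(n)$-local rings this nilpotence is false, and the transfer need not be rationally surjective; see Example~\ref{ex:K}. We show that it suffices to test $[K]$ one geometric point at a time. For $M\in\cD(A)$, define the \emph{Euler characteristic}
\[
\chi_\xi(M)=\rank_{\pi_0E}\pi_0M_\xi-\rank_{\pi_0E}\pi_1M_\xi\in\Z .
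\]

\begin{maintheorem}\label{main}
Let $A\to B$ be a map of $T(n)$-local commutative ring spectra with $B\in\cD(A)$. Suppose that the following holds.
\begin{itemize}
\item[{$[\chi]$}] For each geometric point $\xi$ of $A$ there is a dualizable $B$-module $M$ whose underlying $A$-module satisfies $\chi_\xi(M)\ne0$.
\end{itemize}
Then the descent map \eqref{eq:descent} is an equivalence for every associative $A$-algebra $R$.
\end{maintheorem}

In particular, it is enough that $\chi_\xi(B)\neq0$ for all $\xi$. No group action and no separability are assumed. We show in Section~\ref{sec:assumption} that $[\chi]$ holds for finite flat extensions, for Galois extensions, and whenever $[K]$ holds.

Behind the Main Theorem is a substitute for the nilpotence of classes of rank zero. By Lemma~\ref{compact} we have $LK(A)\simeq LK(\cD(A))$, so every dualizable module has a class in $\pi_0LK(A)$.

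\begin{technical}\label{technical}
Let $A$ be a $T(n)$-local commutative ring spectrum. For a subset $S\subseteq K_0(\cD(A))$ the following are equivalent.
\begin{enumerate}
\item For each geometric point $\xi$ there is an $s\in S$ with $\chi_\xi(s)$ prime to $p$.
\item The ideal generated by $S$ contains an element that is invertible in $\pi_0LK(A)$.
\end{enumerate}
\end{technical}

One consequence is a chromatic version of a theorem of Tabuada and Van den Bergh \cite{TVdB}. Recall that an Azumaya algebra $\Lambda$ over $A$ is dualizable and satisfies $\Lambda\otimes_A\Lambda^\op\simeq\End_A(\Lambda)$.

\begin{corollary}\label{azumaya}
If $\Lambda$ is a $T(n)$-local Azumaya algebra over $A$ and every $\chi_\xi(\Lambda)$ is prime to $p$, then $LK(A)\to LK(\Lambda)$ is an equivalence.
\end{corollary}

The method also settles the descent question for arbitrary actions of finite groups on commutative rings. By \cite{CMNN2}, the map below is an equivalence for $p$-groups, and it can fail to be one for other groups. We say that $g$ \emph{fixes} a geometric point $\xi$ if $\xi\circ g$ and $\xi$ are homotopic as maps of commutative ring spectra.

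\begin{theorem}\label{assembly}
Let a finite group $G$ act on a $T(n)$-local commutative ring spectrum $B$. The assembly map
\[
LK(B)_{hG}\longrightarrow LK(B\rtimes G)
\]
is an equivalence if and only if no element of prime order $\ell\ne p$ fixes a geometric point of $B$.
\end{theorem}

Our approach is adapted from the work of L\"uck, Reich, Rognes, and Varisco \cite{LRRV}, which generalizes \cite{BHM}. They follow an assembly map along the cyclotomic trace to topological Hochschild homology, which for a group ring is indexed by free loops. There they identify the loops that the assembly map reaches, separate these from the rest, and carry the conclusion back to $K$-theory. We do the same for the transfer along $A\to B$, with loops based at geometric points of $A$. The idea that the trace loses nothing at heights at least two is due to Land, Mathew, Meier, and Tamme \cite{LMMT}, who applied it to the assembly map for the family of cyclic subgroups.

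\section{Discussion of the assumption}\label{sec:assumption}

In this section we compare Assumption $[\chi]$ with the hypotheses of earlier results.

Let $E$ be a Lubin--Tate theory. Then $\cO=\pi_0E$ is a complete regular local ring with maximal ideal $\fm\ni p$, and $\pi_*E=\cO[u^{\pm1}]$ with $|u|=2$. The dualizable $T(n)$-local $E$-modules are the perfect ones \cite[Proposition~10.11]{Mat1}. By regularity these are finite cell modules, so $\chi$ identifies $K_0(E)$ with $\Z$. Thus $\chi_\xi$ is the ring homomorphism $K_0(\cD(A))\to K_0(E)=\Z$ induced by $\xi$.

\begin{proposition}\label{cases}
Assumption $[\chi]$ holds in each of the following cases.
\begin{enumerate}
\item $A\to B$ is finite flat.
\item $A\to B$ is a $T(n)$-local Galois extension with finite group $G$.
\item $B\in\cD(A)$, and a nonzero multiple of $1$ lies in the image of the transfer $K_0(\cD(B))\to K_0(\cD(A))$. This is so if $B$ is perfect and $[K]$ holds.
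\end{enumerate}
\end{proposition}

\begin{proof}
For (i) take $M=B$, and for (iii) apply $\chi_\xi$. In case (ii), $B$ is dualizable by \cite[Proposition~6.2.1]{Rog}. We use the facts (F3) and (F4) recalled in Section~\ref{sec:conventions}. Since $A\simeq B^{hG}\simeq B_{hG}$, the fiber $B_\xi$ is nonzero, so it has a geometric point $B_\xi\to E'$. From $B\otimes_AB\simeq\prod_GB$ we get $E'\otimes_AB\simeq\prod_GE'$. Hence $\chi_\xi(B)=|G|$.
\end{proof}

So Theorem~\ref{flat} is a special case of the Main Theorem. In case (ii), with $R=A$, the target of \eqref{eq:descent} is $LK(B)^{hG}$.

\begin{example}\label{ex:K}
Condition (iii) is strictly stronger than $[\chi]$. The map $A=E^{BC_p}\to B=E$ is a $C_p$-Galois extension \cite[Theorem~5.4.4]{Rog}. For $M\in\cD(A)$, a generator of $C_p$ acts $E$-linearly on $B\otimes_AM$. Its trace defines a ring homomorphism $K_0(\cD(A))\to\cO$. If $M$ is a $B$-module, then the action is induced from the trivial group, and the trace is zero. So (iii) fails, and $[B]-p$ is a class of rank zero that is not nilpotent.
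\end{example}

\section{Strategy of the proof and outline}

The Main Technical Theorem is deduced in Section~\ref{sec:units} from the next two results. The first computes classes from $K_0$ on the geometric points of topological Hochschild homology. The second transports this information to $K$-theory, one height up.

\begin{theorem}[Unipotence Theorem]\label{unipotence}
Let $A$ be a $T(n)$-local commutative ring spectrum, let $t\colon\THH(\cD(A))\to E$ be a geometric point, and let $\xi$ be its restriction to $A$. Then $t(x)\equiv\chi_\xi(x)\pmod\fm$ for every $x\in K_0(\cD(A))$.
\end{theorem}

\begin{theorem}[Detection Theorem]\label{detection}
Let $\cD$ be a small, idempotent complete, stable, symmetric monoidal category with biexact tensor product, and let $x\in K_0(\cD)$. Suppose that $\THH(\cD)[x^{-1}]$ is $T(n)$-acyclic. Then $K(\cD)[x^{-1}]$ is $T(n+1)$-acyclic, and $c-x$ is invertible in $\pi_0LK(\cD)$ for every integer $c$ prime to $p$.
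\end{theorem}

The Unipotence Theorem is proved in Section~\ref{sec:THH}. A point of $\THH$ is a loop, and the value of $[M]$ on it is the trace of the monodromy of $M$. We show that this monodromy is unipotent modulo $\fm$.

The Detection Theorem is proved in Section~\ref{sec:TC}. We construct a category $\cW$ over $\cD$ for which $X=\THH(\cW)$ is connective, and consider the maps
\begin{equation}\label{eq:main-diagram}
K(\cD)[x^{-1}]\longleftarrow K(\cW)[x^{-1}]\overset{\tau}{\longrightarrow}\TC(X)[x^{-1}]\overset{\sigma}{\longrightarrow}\TC(X[x^{-1}]).
\end{equation}
We show that the cyclotomic trace $\tau$ and the interchange map $\sigma$ are $T(n+1)$-equivalences, and that the last term is $T(n+1)$-acyclic. Inverting $x$ plays the role that the projection onto a set of conjugacy classes plays in \cite{LRRV}. It has the advantage of always respecting the cyclotomic structure. The map $\sigma$ interchanges a limit with a colimit, a step that requires finiteness assumptions in \cite{LRRV}. Here it is handled by a theorem of Clausen, Mathew, and Morrow.

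If the Euler characteristics in $[\chi]$ are prime to $p$, then the Main Theorem follows by a transfer argument. In general we first lower their $p$-adic valuations by means of extended powers; see Section~\ref{sec:powers}. Theorem~\ref{assembly} is proved in Section~\ref{sec:assembly}.

\begin{remark}[Limits of the method]
We prove nothing for $n=0$, since the cyclotomic trace is not a $T(1)$-equivalence in general. We also do not decide whether descent holds for faithful dualizable algebras that violate $[\chi]$. For infinite Galois extensions, hyperdescent is known to fail \cite{BHLS}.
\end{remark}

\section{Conventions}\label{sec:conventions}

\subsection{Rings and modules}
Category means $\infty$-category, ring means $\mathbb E_1$-ring spectrum, and commutative means $\mathbb E_\infty$. We use nonconnective $K$-theory. Fix a finite $p$-torsion spectrum $V$ of type $n$.

For a $T(n)$-local ring $R$, let $\Mod(R)$ be the category of $T(n)$-local $R$-modules. Tensor products and colimits of such modules are $T(n)$-localized, and homotopy orbits of $LK$ are $T(n+1)$-localized. The spectra $\THH$ and $\TC$ are formed without any localization. By (F1) below, $T(n)$-localizing the algebras in \eqref{eq:descent} has no effect, so we assume that they are $T(n)$-local.

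\subsection{Results from the literature}
We use the following theorems.
\begin{enumerate}[label=(F\arabic*)]
\item A map of rings that is a $T(n)\oplus T(n+1)$-equivalence induces an equivalence on $LK$ \cite[Purity Theorem]{LMMT}. If a commutative ring $R$ is $T(n)$-acyclic, then $LK(R)=0$ \cite[Theorem~A]{CMNN2}.
\item For a connective ring $R$, the trace $K(R)\to\TC(R)$ is a $T(n+1)$-equivalence \cite[Introduction and Section~4]{LMMT}. The functor $\TC/p$ preserves colimits of connective cyclotomic spectra \cite[Corollary~2.15]{CMM}.
\item For any $m\ge1$, a commutative ring that is not $T(m)$-acyclic maps to a Lubin--Tate theory of height $m$ over an algebraically closed field \cite[Theorem~D]{BSY}. For $E$ of height $n$ we have $LK(E)\ne0$ \cite[Theorem~A]{Yuan}.
\item In $T(m)$-local spectra, the norm map from homotopy orbits to homotopy fixed points of a finite group is an equivalence \cite{Kuhn}.
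\item Let a finite $p$-group $P$ act on a small idempotent complete stable category $\cC$ with $L_n^f$-local mapping spectra. Then $LK(\cC)_{hP}\to LK(\cC_{hP})$ is an equivalence \cite[Theorem~C and Proposition~4.1]{CMNN2}.
\end{enumerate}
We also use that $\THH$ is a lax symmetric monoidal localizing invariant with values in cyclotomic spectra, that $K$ and $\THH$ preserve filtered colimits, and that the cyclotomic trace is multiplicative; see \cite{BGT,NS}.

\subsection{Compact objects}
Let $\cK(R)$ be the category of compact objects of $\Mod(R)$. It is the thick subcategory generated by $V\otimes R$, so it lies in $\Perf(R)$. Tensoring with a dualizable object preserves compactness. In particular, $V\otimes M\in\cK(A)$ for all $M\in\cD(A)$.

If a finite group $G$ acts on $R$, then $\Mod(R\rtimes G)\simeq\Mod(R)^{hG}$ and $\cK(R\rtimes G)\simeq\cK(R)_{hG}$. The $R\rtimes G$-module $V\otimes R$ is compact, since $(-)^{hG}$ preserves colimits by (F4).

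Versions of the following lemma appear in \cite{CMNN2,BCSY}.

\begin{lemma}\label{compact}
Let $\cC_0\subseteq\cC$ be a thick subcategory that contains $V\otimes M$ for every $M\in\cC$. Then the inclusion induces an equivalence on $LK$ and a $T(n)$-equivalence on $\THH$. This applies to $\cK(R)\subseteq\Perf(R)$ and to $\Perf(A)\subseteq\cD(A)$.
\end{lemma}

\begin{proof}
In the Verdier quotient every object satisfies $V\otimes M=0$. So its endomorphism rings are $T(m)$-acyclic for all $m\ge n$. The idempotent completion of the quotient is a filtered union of categories of perfect modules over these rings. Hence its $\THH$ is $T(n)$-acyclic, and its $LK$ vanishes by (F1). Now apply the localization sequences.
\end{proof}

\section{Topological Hochschild homology}\label{sec:THH}

This section contains the proof of the Unipotence Theorem~\ref{unipotence}. The description of Chern characters as traces of monodromy is due to To\"en and Vezzosi \cite{TV}. For the role of loops in Galois descent for $\THH$, compare \cite{Mat2}. We begin with linear algebra over $E$.

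\begin{lemma}\label{trace}
Let $N$ be a perfect $E$-module, and let $\nu$ be an endomorphism of $N$ such that $V\otimes\nu$ is nilpotent. Then $\tr(1+\nu)\equiv\chi(N)\pmod\fm$.
\end{lemma}

\begin{proof}
Let $\Gamma\subseteq\pi_0\End_E(N)$ be the $\cO$-subalgebra generated by $\nu$. It is commutative and finite over the complete local ring $\cO$, hence a finite product of local rings. Let $e$ be the idempotent of those factors in which $\nu$ is a unit. On the summand $eN$ the map $\nu$ is an equivalence, so $V\otimes eN=0$. As $eN$ is $T(n)$-local, it follows that $e=0$. Thus $\nu$ lies in every maximal ideal of $\Gamma$.

Let $F$ be the fraction field of $\cO$, and let $\bar\cO$ be the integral closure of $\cO$ in an algebraic closure of $F$. Inverting the nonzero elements of $\cO$ turns $E$ into a commutative ring with homotopy $F[u^{\pm1}]$. On modules over this ring, $\pi_*$ is symmetric monoidal. Therefore
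\[
\tr(1+\nu)=\chi(N)+\sum_i\lambda_i-\sum_j\mu_j ,
\]
where $\lambda_i$ and $\mu_j$ are the eigenvalues of $\nu$ on $\pi_0N\otimes_\cO F$ and $\pi_1N\otimes_\cO F$. Each eigenvalue is the image of $\nu$ under a map of $\cO$-algebras $\Gamma\to\bar\cO$. A maximal ideal $\bar\fm$ of $\bar\cO$ pulls back to a maximal ideal of $\Gamma$, so it contains all the eigenvalues. Hence $\tr(1+\nu)-\chi(N)$ lies in $\cO\cap\bar\fm=\fm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unipotence}]
Write $\cD=\cD(A)$. The spectrum $\THH(\cD)$ is the coend, enriched in spectra, of the functor
\[
(N,M)\longmapsto\map_\cD(N,M)\simeq N^\vee\otimes_AM .
\]
The class of $M$ is the image of its identity under $\End(M)\to\THH(\cD)$. The product on $\THH(\cD)$ is induced by the tensor product of endomorphisms. So the $A$-module structure given by the ring map $A=\End(A)\to\THH(\cD)$ is the one induced by the $A$-module structures on the mapping spectra.

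View $E$ as an $A$-algebra through $\xi$, so that $t$ is $A$-linear. Since $E$ is $T(n)$-local, duality gives an equivalence
\[
\map_A(N^\vee\otimes_AM,E)\simeq\map_E(M_\xi,N_\xi),
\]
natural in $M$ and $N$. Passing to ends identifies $\map_A(\THH(\cD),E)$ with the spectrum of natural endomorphisms of the exact functor $M\mapsto M_\xi$. Let $\gamma$ be the endomorphism that corresponds to $t$. By construction, $t$ sends the class of $f\in\pi_0\End(M)$ to $\tr(\gamma_M\circ f_\xi)$. In particular,
\begin{equation}\label{eq:monodromy}
t([M])=\tr(\gamma_M)\qquad\text{and}\qquad\gamma_A=t(1)=1 .
\end{equation}

Put $\nu=\gamma-1$. The objects $M$ for which $\nu_M$ is nilpotent form a thick subcategory of $\cD$. It contains $A$, and therefore all of $\Perf(A)$. For any $M\in\cD$, the module $V\otimes M$ is perfect, and $\nu_{V\otimes M}=V\otimes\nu_M$ by exactness. So $V\otimes\nu_M$ is nilpotent. Lemma~\ref{trace} and \eqref{eq:monodromy} now give $t([M])\equiv\chi_\xi(M)\pmod\fm$.
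\end{proof}

\section{Topological cyclic homology and the Detection Theorem}\label{sec:TC}

We now prove Theorem~\ref{detection}. The first step bounds the height of the fixed points of a circle action. The ring map in its proof was used in the opposite direction by Yuan \cite{Yuan}, to show that $K$-theory does not vanish.

\begin{lemma}\label{circle}
Let $Y$ be a commutative ring with an $S^1$-action. If $Y$ is $T(n)$-acyclic, then $Y^{hS^1}$ and $(Y^{tC_p})^{hS^1}$ are $T(n+1)$-acyclic.
\end{lemma}

\begin{proof}
The ring $\THH(Y)$ is the free commutative ring with $S^1$-action on $Y$ \cite[Proposition~IV.2.2]{NS}. So the identity of $Y$ extends to an equivariant ring map $\THH(Y)\to Y$. Together with the trace and the canonical map to the Tate construction, it gives ring maps
\[
K(Y)\longrightarrow\THH(Y)^{hS^1}\longrightarrow Y^{hS^1}\longrightarrow(Y^{tC_p})^{hS^1}.
\]
The first ring is $T(n+1)$-acyclic by (F1). Hence so are the others.
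\end{proof}

The second step replaces $\cD$ by a category to which trace methods apply.

\begin{lemma}\label{envelope}
For $\cD$ as in Theorem~\ref{detection}, there is an exact symmetric monoidal functor $q\colon\cW\to\cD$ from a category of the same kind, with the following properties.
\begin{enumerate}
\item The map $K_0(\cW)\to K_0(\cD)$ is surjective.
\item The spectrum $\THH(\cW)$ is connective, and $\THH(q)$ is a $T(n)$-equivalence.
\item The trace $K(\cW)\to\TC(\cW)$ is a $T(n+1)$-equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\cD$ as an additive category. Let $\cW$ consist of the compact objects in the category of finite product preserving functors from $\cD^\op$ to spectra, with the Day convolution product \cite[Section~4.8.1]{Lur}. The Yoneda functor $j\colon\cD\to\cW$ is symmetric monoidal, and
\[
\map_\cW(jM,jN)\simeq\tau_{\ge0}\map_\cD(M,N).
\]
By the universal property of $\cW$, there is an exact symmetric monoidal functor $q$ with $qj\simeq\mathrm{id}$. This gives (i).

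Order the objects of $\cD$ by declaring $M\le N$ if $M$ is a retract of a finite sum of copies of $N$. This preorder is directed. The thick subcategories generated by $jM$ and by $M$ exhibit $q$ as the filtered colimit of the functors
\[
\Perf\bigl(\tau_{\ge0}\End(M)\bigr)\longrightarrow\Perf\bigl(\End(M)\bigr).
\]
Connective covers are $T(n)$-equivalences, because $n\ge1$. Moreover, $T(n)$-equivalences are closed under tensor products and colimits. This proves (ii). Finally, (iii) follows from the two statements in (F2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{detection}]
Lift $x$ to $K_0(\cW)$, and denote the lift by $x$ as well. Let $X=\THH(\cW)$. Multiplication by $x$ is the difference of the maps induced by two exact endofunctors of $\cW$. It is therefore a self-map of the cyclotomic spectrum $X$, compatible with the trace. Its telescope $X[x^{-1}]$ is a connective cyclotomic spectrum, and we obtain the maps \eqref{eq:main-diagram}. The map $\tau$ is a $T(n+1)$-equivalence by Lemma~\ref{envelope}(iii), and $\sigma$ is one by (F2).

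As a spectrum with $S^1$-action, $X[x^{-1}]$ is the localization of the commutative ring $X$ at an element of $\pi_0X^{hS^1}$. So it is a commutative ring with $S^1$-action. It is $T(n)$-acyclic by Lemma~\ref{envelope}(ii) and the hypothesis. After $p$-completion there is a fiber sequence \cite[Section~II.4]{NS}
\[
\TC(X[x^{-1}])\longrightarrow X[x^{-1}]^{hS^1}\longrightarrow\bigl(X[x^{-1}]^{tC_p}\bigr)^{hS^1}.
\]
Lemma~\ref{circle} shows that $\TC(X[x^{-1}])$ is $T(n+1)$-acyclic. Hence so is the ring $K(\cW)[x^{-1}]$, and so is its module $K(\cD)[x^{-1}]$.

Let $Q$ be the cofiber of $c-x$ on $K(\cD)_{(p)}$. Since $c-x$ acts nilpotently on $Q$ and $c$ acts invertibly, $x$ acts invertibly. Thus $Q\simeq Q[x^{-1}]$ is $T(n+1)$-acyclic, which is the last claim.
\end{proof}

\section{Invertible classes}\label{sec:units}

Here we combine the two preceding sections.

\begin{proof}[Proof of Theorem~\ref{technical}]
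Write $\cD=\cD(A)$, and assume (i). Let $Y$ be obtained from $\THH(\cD)$ by inverting $1-s^{p-1}$ for all $s\in S$. Suppose that $t$ is a geometric point of $Y$, with restriction $\xi$ to $A$. Choose $s\in S$ with $\chi_\xi(s)$ prime to $p$. By Theorem~\ref{unipotence} we have $t(1-s^{p-1})\in\fm$, which is impossible for a unit. So $Y$ has no geometric point, and it is $T(n)$-acyclic by (F3).

We may take $T(n)$ to be a ring, and a filtered colimit of rings vanishes only if one of its terms does. Hence $\THH(\cD)[x^{-1}]$ is $T(n)$-acyclic for some finite product
\[
x=(1-s_1^{p-1})\cdots(1-s_r^{p-1}).
\]
By Theorem~\ref{detection}, $1-x$ is invertible in $\pi_0LK(\cD)$. It lies in the ideal generated by $S$, so (ii) holds.

Now suppose that (i) fails at $\xi\colon A\to E$. Then the ideal generated by $S$ maps into $p\Z\subseteq K_0(E)$. But $p$ is not invertible in the nonzero $p$-complete ring $LK(E)$. So (ii) fails.
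\end{proof}

\begin{proof}[Proof of Corollary~\ref{azumaya}]
Extension and restriction of scalars give functors between $\cK(A)$ and $\cK(\Lambda)$. One composite is the tensor product with the $A$-module $\Lambda$. The other is given by the bimodule
\[
\Lambda\otimes_A\Lambda\simeq\End_A(\Lambda)\simeq\Lambda\otimes_A\Lambda^\vee,
\]
where $\Lambda\otimes_A\Lambda^\op$ acts on the last term through the factor $\Lambda$. So it is the tensor product with the $A$-module $\Lambda^\vee$. Both $[\Lambda]$ and $[\Lambda^\vee]$ are invertible in $\pi_0LK(A)$ by Theorem~\ref{technical}. The claim follows from Lemma~\ref{compact}.
\end{proof}

\section{Extended powers and the proof of the Main Theorem}\label{sec:powers}

The result of this section shows that, under Assumption $[\chi]$, the $K$-theory of $R$ is a natural retract of the sources of finitely many assembly maps. The Main Theorem is a formal consequence.

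Let $P_k$ be the $k$-fold iterated wreath product of $C_p$, acting on $p^k$ letters. Put $B_k=B^{\otimes_Ap^k}$, with the permutation action of $P_k$.

\begin{theorem}\label{retract}
Under the hypotheses of the Main Theorem, there are integers $k_1,\dots,k_r\ge0$ and maps
\[
LK(R)\longrightarrow\bigoplus_{i=1}^rLK(B_{k_i}\otimes_AR)_{hP_{k_i}}\longrightarrow LK(R),
\]
natural in the $A$-algebra $R$, whose composite is an equivalence.
\end{theorem}

For $M\in\cD(A)$ define $\alpha(M)=(M^{\otimes p})_{hC_p}$. This module is again dualizable. Indeed, if a finite group $P$ acts on $N\in\cD(A)$, then (F4) gives
\[
\map_A(N_{hP},Z)\simeq(N^\vee\otimes_AZ)^{hP}\simeq(N^\vee)_{hP}\otimes_AZ
\]
for all $Z\in\Mod(A)$. The operation $\alpha$ commutes with base change, and its iterates are $\alpha^k(M)\simeq(M^{\otimes p^k})_{hP_k}$. We borrow from Carmeli, Schlank, and Yanovski \cite{CSY} the idea of using such an operation to lower $p$-adic valuations.

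\begin{lemma}\label{alpha}
If $\chi_\xi(M)=c$, then
\[
p\cdot\chi_\xi(\alpha M)=c^p+(p^{n+1}-1)c .
\]
In particular, if $c\ne0$ has $p$-adic valuation $k$, then $\chi_\xi(\alpha^kM)$ is prime to $p$.
\end{lemma}

\begin{proof}
We may assume that $A=E$. Put $d(N)=p\chi(\alpha N)-\chi(N)^p$. A cofiber sequence $N'\to N\to N''$ induces a finite $C_p$-equivariant filtration of $N^{\otimes p}$ with associated graded $(N'\oplus N'')^{\otimes p}$. Its outer layers are $(N')^{\otimes p}$ and $(N'')^{\otimes p}$. Each remaining layer $Z$ is induced from the trivial group, and so satisfies $p\chi(Z_{hC_p})=\chi(Z)$. It follows that $d(N)=d(N')+d(N'')$.

Thus $d$ factors through $K_0(E)=\Z$. The completed $E$-homology of $BC_p$ is free of rank $p^n$ on generators of even degree. Hence $d(E)=p^{n+1}-1$, which proves the formula.

If $c$ has valuation $k\ge1$, then $c^p$ has larger valuation than $(p^{n+1}-1)c$. So $\chi_\xi(\alpha M)$ has valuation $k-1$, and the last claim follows by induction.
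\end{proof}

\begin{proof}[Proof of Theorem~\ref{retract}]
Since $B\in\cD(A)$, dualizable $B$-modules are dualizable over $A$. Let $S$ be the set of classes $[\alpha^kM]$, where $k\ge0$, $M\in\cD(B)$, and $\alpha$ is formed over $A$. By $[\chi]$ and Lemma~\ref{alpha}, $S$ satisfies condition (i) of Theorem~\ref{technical}. Hence there is an element
\[
w=\sum_{i=1}^ry_i\,[\alpha^{k_i}M_i],\qquad y_i\in K_0(\cD(A)),
\]
that is invertible in $\pi_0LK(A)$.

Fix $i$, and abbreviate $k=k_i$, $M=M_i$, and $P=P_k$. Let $\Lambda_R=(B_k\otimes_AR)\rtimes P$. Consider the functors
\[
\Mod(R)\overset{\iota}{\longrightarrow}\Mod(\Lambda_R)\overset{\rho}{\longrightarrow}\Mod(R),
\qquad \iota(Z)=M^{\otimes p^k}\otimes_AZ,\quad \rho(Y)=Y_{hP}.
\]
They are obtained by base change from colimit preserving $\Mod(A)$-linear functors in the case $R=A$, so they are natural in $R$. Their composite is the tensor product with $\alpha^kM$.

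Both functors preserve compact objects. For $\iota$, the object $\iota(V\otimes R)$ is obtained by tensoring the compact $\Lambda_R$-module $V\otimes B_k\otimes_AR$ with the dualizable object $M^{\otimes p^k}$ of $\Mod(B_k)^{hP}$. For $\rho$, we have $\rho(V\otimes\Lambda_R)\simeq V\otimes B_k\otimes_AR$, which is compact over $R$ because $B_k\in\cD(A)$.

By (F5) and Lemma~\ref{compact}, the assembly map is a natural equivalence
\[
LK(B_k\otimes_AR)_{hP}\simeq LK(\cK(\Lambda_R)).
\]
So multiplication by $[\alpha^kM]$ on $LK(R)\simeq LK(\cK(R))$ factors naturally through the left-hand side. Multiplying by $y_i$ and summing over $i$, we obtain maps whose composite is multiplication by $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For a functor $\Psi$ from $A$-algebras to spectra, let $\Psi'(R)$ be the fiber of
\[
\Psi(R)\longrightarrow\Tot\Psi\bigl(B^{\otimes_A(\bullet+1)}\otimes_AR\bigr).
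\]
We must show that $(LK)'(R)=0$.

The ring $B_k$ is a commutative $B$-algebra. So the coaugmented cosimplicial ring $B_k\to B_k\otimes_AB^{\otimes_A(\bullet+1)}$ is split, and $\Psi'=0$ for $\Psi=LK(B_k\otimes_A-)$. By (F4), the functor $(-)_{hP_k}$ preserves limits of $T(n+1)$-local spectra. Hence $\Psi'=0$ also for $\Psi=LK(B_k\otimes_A-)_{hP_k}$. By Theorem~\ref{retract}, a self-equivalence of $(LK)'(R)$ factors through zero.
\end{proof}

\section{Assembly maps for finite groups}\label{sec:assembly}

It remains to prove Theorem~\ref{assembly}. Let $P$ be a Sylow $p$-subgroup of $G$. For $H\le G$, put $\cD_H=\cD(B)^{hH}$, the category of dualizable objects in $\Mod(B)^{hH}$. It contains $\cK(B\rtimes H)$ as a tensor ideal, and Lemma~\ref{compact} applies to this inclusion. Permutation modules define ring homomorphisms from the Burnside ring of $H$ to $K_0(\cD_H)$, compatible with restriction. Let $y$ be the class of $G/P$.

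We first apply the usual transfer argument; compare \cite{Tho,CMNN2}.

\begin{lemma}\label{sylow}
The assembly map of Theorem~\ref{assembly} is an equivalence if and only if $y$ is invertible in $\pi_0LK(\cD_G)$.
\end{lemma}

\begin{proof}
For a category $\cC$ with $G$-action, write $a(\cC)\colon LK(\cC)_{hG}\to LK(\cC_{hG})$ for the assembly map. By Lemma~\ref{compact}, the map in question is $a(\cC)$ for $\cC=\cK(B)$. The diagonal and the direct sum are equivariant functors $\cC\to\prod_{G/P}\cC\to\cC$. The assembly map of the middle term is the assembly map for $P$, which is an equivalence by (F5).

On $LK(\cC)$ the composite induces multiplication by $[G:P]$, so it induces an equivalence on the source of $a(\cC)$. On the target $LK(\cC_{hG})\simeq LK(\cD_G)$ it induces multiplication by $y$. If $y$ is invertible, then $a(\cC)$ is a retract of an equivalence. Conversely, if $a(\cC)$ is an equivalence, then $y$ is invertible by naturality.
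\end{proof}

The next proposition is a twisted version of \cite[Theorem~6.1]{LRRV}, for the family of $p$-subgroups.

\begin{proposition}\label{induction}
Suppose that no element of prime order $\ell\ne p$ fixes a geometric point of $B$. Then $\THH(B\rtimes P)\to\THH(B\rtimes G)$ is surjective on $T(n)$-homology.
\end{proposition}

\begin{proof}
Tensor products in this proof are not localized. Let $H\le G$ and $\Lambda=B\rtimes H$. Then $\Lambda\otimes\Lambda^\op=(B\otimes B^\op)\rtimes(H\times H)$. The bimodule $\Lambda$ is induced from the module $B$ over $(B\otimes B^\op)\rtimes H$, where $H$ is embedded diagonally. Therefore
\[
\THH(B\rtimes H)\simeq\bigl(\Lambda\otimes_{B\otimes B^\op}B\bigr)_{hH}
\simeq\bigoplus_{[g]}\THH(B;g)_{hZ_H(g)},
\]
compatibly with inclusions of subgroups. The sum runs over the conjugacy classes of $H$, the group $Z_H(g)$ is the centralizer, and $\THH(B;g)=Bg\otimes_{B\otimes B^\op}B$.

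The spectrum $\THH(B;g)$ is the coequalizer of $\mathrm{id}$ and $g$ in commutative rings. So a geometric point of it gives a geometric point of $B$ fixed by $g$, and hence by all powers of $g$. If the order of $g$ is not a power of $p$, then there is no such point, and $\THH(B;g)$ is $T(n)$-acyclic by (F3).

Now let $g$ have $p$-power order. A Sylow $p$-subgroup of $Z_G(g)$ contains $g$. After conjugating this subgroup into $P$, we may assume that $g\in P$ and that $Z_P(g)$ has index prime to $p$ in $Z_G(g)$. By the transfer,
\[
\THH(B;g)_{hZ_P(g)}\longrightarrow\THH(B;g)_{hZ_G(g)}
\]
is $p$-locally split surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{assembly}]
Assume first that no element of prime order $\ell\ne p$ fixes a geometric point. Let
\[
f(T)=\prod_{Q\le P}\bigl(T-|(G/P)^Q|\bigr)\in\Z[T].
\]
Each number $|(G/P)^Q|$ is congruent to $[G:P]$ modulo $p$, so $f(0)$ is prime to $p$. The restriction of $x=f(y)$ to the Burnside ring of $P$ is zero, because all its fixed point counts vanish.

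By the projection formula, $x$ annihilates the image of
\[
T(n)_*\THH(\cK(B\rtimes P))\longrightarrow T(n)_*\THH(\cK(B\rtimes G)).
\]
By Proposition~\ref{induction} and Lemma~\ref{compact}, this map is surjective, and its target is $T(n)_*\THH(\cD_G)$. Thus $\THH(\cD_G)[x^{-1}]$ is $T(n)$-acyclic. Theorem~\ref{detection} shows that $f(0)-f(y)$ is invertible in $\pi_0LK(\cD_G)$. This element is a multiple of $y$, so Lemma~\ref{sylow} applies.

Conversely, suppose that a generator of a subgroup $C$ of prime order $\ell\ne p$ fixes $\xi\colon B\to E$. Then $\xi$ is equivariant for the action of $\Z$ on $B$ through $\Z\to C$ and the trivial action on $E$. The fiber of $B\Z\to BC$ is a circle on which $C$ acts by rotation. By adjunction we obtain a $C$-equivariant ring map $B\to E^{S^1}$. Since $\ell$ is invertible in $E$, the equivariant map $E^{S^1/C}\to E^{S^1}$ is an equivalence. Evaluating at a point of $S^1/C$ gives a ring map $B\to E$ that is equivariant for the trivial $C$-action on $E$.

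This map induces an exact symmetric monoidal functor $\cD_G\to\Fun(BC,\Perf(E))$. As $C$ acts freely on $G/P$, the functor sends $y$ to a multiple of the class $z$ of the regular representation. Suppose that the assembly map is an equivalence. Then $z$ is invertible in $\pi_0LK(\Fun(BC,\Perf(E)))$ by Lemma~\ref{sylow}. Since $z^2=\ell z$, we get $z=\ell$.

The exact functor to $\Perf(E)$ that sends $N$ to the cofiber of $N^{hC}\to N$ takes $1$ to $0$ and $z$ to $\ell-1$. Hence $\ell-1=0$ in $\pi_0LK(E)$. But by (F3) the ring $LK(E)$ maps to a Lubin--Tate theory, whose $\pi_0$ has characteristic zero. This is a contradiction.
\end{proof}

\end{document}
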